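\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Reconstruction of stationary sceneries]{Reconstruction of Stationary Sceneries\\ from a Single Brownian Path}
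\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the colors seen at integer times along one Brownian path determine the law of an ergodic semicontinuous scenery on $\R^d$, in every dimension, modulo orthogonal transformations. This remains true if the motion is subject to an unknown stationary gradient drift.
\end{abstract}

\maketitle

\section{Introduction}

A scenery is a coloring of a space, and its record is the list of colors reported by a random walker who does not report its position. In the classical model the scenery is a map from $\Z^d$ to $\{0,1\}$ and the walker performs a simple random walk. Here the lattice is replaced by $\R^d$ and the walk by a diffusion, sampled at integer times.

Let $(\Omega,\mathcal F,\PP)$ be a probability space with a jointly measurable, measure preserving action $(\tau_x)_{x\in\R^d}$ of $\R^d$. For a function $F$ on $\Omega$ and a set $A\subset\Omega$ we write $F^\om(x)=F(\tau_x\om)$ and $A^\om=\{x:\tau_x\om\in A\}$. We pick measurable functions $\xi,V:\Omega\to\R$, the scenery and the potential, such that
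\begin{gather}
\text{for a.e. }\om,\ \ \xi^\om\text{ is lower semicontinuous at almost every point of }\R^d,\label{hypxi}\\
V^\om\in C^\infty(\R^d)\text{ for every }\om,\quad\text{and}\quad \E\, e^{-V}<\infty.\label{hypV}
\end{gather}
These data will be called a medium, and the medium is ergodic if the action is. Condition \eqref{hypxi} holds for continuous fields, for indicator functions of arbitrary open sets, and for colorings whose discontinuities have measure zero, such as colored Poisson--Voronoi tessellations or Boolean models of unit balls. Condition \eqref{hypV} holds for $V=0$ and for smooth Gaussian fields. No independence of $\xi$ and $V$ is assumed. Let $W$ be a standard Brownian motion independent of $\om$, and let
\begin{equation}\label{sde}
dX_t=dW_t-\tfrac12\nabla V^\om(X_t)\,dt,\qquad X_0=0.
\end{equation}
We shall see below that $X$ does not explode. The record of the medium is the random sequence
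\begin{equation}\label{record}
Y_n=\xi^\om(X_n),\qquad n=0,1,2,\dots
\end{equation}
The question we study is whether this sequence determines the law of the field $\xi^\om$.

On the lattice, distinguishing sceneries by their records was studied by Benjamini and Kesten \cite{BeKe}. Matzinger \cite{Mat} reconstructed almost every two-color scenery on $\Z$, L\"owe and Matzinger \cite{LoMa} treated $\Z^2$ with many colors, and Lindenstrauss \cite{Lin} found indistinguishable sceneries on $\Z$. See \cite{dHS} for a survey. A transient walk misses part of the scenery, but its record could still determine the law of the scenery. In one dimension the law can indeed be recovered. This was shown for periodic sceneries by Matzinger and Lember \cite{MaLe}, and in general by Dekking and Liardet.

\begin{thm}[\cite{DL}]\label{thmDL}
The law of the record of an ergodic two-color scenery on $\Z$ along a symmetric simple random walk determines the law of the scenery up to reflection.
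\end{thm}

The analogue on $\Z^2$ is false, by the locally biased functions of Gross and Grupel \cite{GG}. For instance, in each of the colorings $x_1 \bmod 2$ and $\lfloor (x_1+x_2)/2\rfloor \bmod 2$ every site has two neighbors of each color. After a random translation, both records are sequences of independent fair bits.

Less is known in the continuum. Burdzy \cite{Bur} and Matzinger and Popov \cite{MaPo} considered problems on the line, and the result closest to ours is due to Gross.

\begin{thm}[\cite{Gro}]\label{thmGross}
Let $f$ be the indicator function of an open subset of the torus $(\R/2\pi\Z)^d$ whose boundary has measure zero. If $v_1,\dots,v_d$ are rationally independent, then $(f(W_t+tv))_{t\ge0}$ almost surely determines $f$ almost everywhere, up to a translation. If $d=1$ and $v=0$, it does so up to a translation and a reflection.
\end{thm}

The proof of Theorem \ref{thmGross} inverts a Vandermonde system, and requires the Fourier coefficients of the transition density to be distinct. For Brownian motion without drift they are constant on spheres. The correlations of the record then involve the lengths of the successive wave vectors, but not the angles between them. As far as we know, the problem has remained open for $d\geq 2$, and a non-periodic scenery also brings in a continuous spectrum. We settle it for all sceneries satisfying \eqref{hypxi}, and we allow the walker to have a drift which the observer does not know.

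\begin{thm}\label{main}
Let $d\ge1$, and let two ergodic media on $\R^d$ be given, with sceneries $\xi_1,\xi_2$ and potentials $V_1,V_2$. Suppose that the laws of their records \eqref{record} are not mutually singular. Then there exists $O\in \mathrm O(d)$ such that the fields
\begin{equation}\label{conclusion}
(\xi_2^\om(x))_{x\in\R^d}\quad\text{and}\quad(\xi_1^\om(Ox))_{x\in\R^d}
\end{equation}
have the same finite dimensional distributions.
\end{thm}

The proof shows that, with probability one, the frequencies of finite patterns in a single record determine the law of the scenery modulo $\mathrm O(d)$. When $V_1=V_2=0$ the converse of the theorem holds by the rotation invariance of $W$, so nothing more can be recovered. Taking $\xi=V$, one finds that the successive energies along one trajectory of \eqref{sde} determine the law of the energy landscape modulo $\mathrm O(d)$. We note two further consequences.

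\begin{cor}\label{corwalk}
If $V_1=V_2=0$, Theorem \ref{main} remains true when $(X_n)$ is replaced by a random walk whose steps have characteristic function $\Theta(|\eta|^2)$, with $\Theta$ injective on $[0,\infty)$. This includes the isotropic stable walks.
\end{cor}

\begin{cor}\label{corper}
Let $f_1,f_2:\R^d\to\R$ be Borel functions which are lower semicontinuous almost everywhere and periodic with respect to two, possibly different, lattices. If the laws of $(f_1(W_n))_{n\ge0}$ and $(f_2(W_n))_{n\geq 0}$ are not mutually singular, then $f_2=f_1\circ\sigma$ a.e.\ for some isometry $\sigma$ of $\R^d$.
\end{cor}

One cannot dispense with stationarity. In some dimensions, Ferus, Karcher and M\"unzner \cite{FKM} constructed non-congruent homogeneous quartic polynomials $f_1,f_2$ with $|\nabla f_j|^2=16|x|^6$ and $\Delta f_j=c|x|^2$, for the same $c$. By the skew product decomposition of Brownian motion, $f_1(W)$ and $f_2(W)$ have the same law. On the other hand, we do not know whether \eqref{hypxi} can be removed. We make no claim about recovering $V$ when it is not part of the scenery.

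We now put the problem in operator form. After adding a constant to $V$ we assume that $\E\,e^{-V}=1$, and we set
\[
\PP_V=e^{-V}\PP,\qquad L^2(\Omega)=L^2(\Omega,\PP_V),\qquad d\mu_\om=e^{-V^\om}dx,\qquad L_\om=-\Delta+\nabla V^\om\cdot\nabla .
\]
We write $B(r)$ for the open ball of radius $r$ about the origin. For measurable $F\geq0$ and $K\subset\R^d$, stationarity gives
\begin{equation}\label{campbell}
\E\int_K F^\om\,d\mu_\om=|K|\int_\Omega F\,d\PP_V .
\end{equation}
In particular, a measurable property holds almost surely if and only if it holds at almost every point of almost every orbit. We shall use this without comment.

The operator $L_\om$ is nonnegative and essentially self-adjoint on $C_0^\infty(\R^d)\subset L^2(\mu_\om)$, and $e^{-tL_\om/2}$ has a positive symmetric kernel $p_t^\om$ with respect to $\mu_\om$. By \eqref{campbell} and the Borel--Cantelli lemma, $\mu_\om(B(r))=O(r^{d+2})$ outside an invariant null set, which we discard. Polynomial volume growth implies that \eqref{sde} does not explode. For these facts see \cite{Gri}.

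As usual \cite[Chapter 9]{KLO}, the medium seen from the walker, $\om_t=\tau_{X_t}\om$, is a Markov process with semigroup
\[
\cP_tF(\om)=\int p_t^\om(0,y)F^\om(y)\,d\mu_\om(y).
\]
Since $p_t^{\tau_z\om}(x,y)=p_t^\om(x+z,y+z)$, the operators $\cP_t$ are self-adjoint contractions of $L^2(\Omega)$. The semigroup is strongly continuous, because bounded functions that are continuous along orbits are dense. We write $\cP_t=e^{-t\cL/2}$ with $\cL\geq0$. Then $Y_n=\xi(\om_n)$, and the law of the record involves only $\cP_1$ and the sets $\{\xi\le q\}$. So we define
\begin{equation}\label{defN}
\cN=\text{the von Neumann algebra on $L^2(\Omega)$ generated by }\cP_1\text{ and the }1_{\{\xi\le q\}},\ q\in\R .
\end{equation}
Here functions act by multiplication. Since $\cL=-2\log\cP_1$, every bounded Borel function of $\cL$ belongs to $\cN$. In particular $\cN$ contains the solution operators of the wave equation.

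It is classical that a function of a Markov chain should be studied through the algebra generated by these operators \cite{BlKo}. Our task is to find enough multiplication operators in $\cN$, and we do this in three steps. First we show that $\cN$ contains the bounded functions of the distance to any set whose indicator it contains. This adapts the Boundary Control Method of Belishev and Kurylev \cite{Bel,BK}, in which Tataru's theorem \cite{Tat} identifies abstractly defined projections with characteristic functions of domains of influence. See \cite{Bel2} for a formulation in terms of lattices of subspaces, and \cite{HS} for the use of a support theorem to this end on a noncompact manifold. Next we show that if $\cN$ contains regular functions $h$ and $k$, then it contains $k(x+\nabla h(x))$. For this we conjugate by $e^{i\la h}$ and let $\la\to\infty$, a device also used in bilinear control \cite{DN}. Finally, a volume argument, related to the integral formulas for foliations in \cite{BLR}, shows that the scenery is constant in the directions that these gradients miss.

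\section{The Support Theorem}

In this section and the next two, the medium need not be ergodic. For a measurable set $A\subset\R^d$, let
\[
d_A(x)=\inf\{r>0:\ |A\cap(x+B(r))|>0\}\in[0,\infty].
\]
This function is either $1$-Lipschitz or identically infinite. It vanishes a.e.\ on $A$, and it is the usual distance to $A$ if $A$ is open. For measurable $A\subset\Omega$ we set $d_A(\om)=d_{A^\om}(0)$. This is measurable by Fubini's theorem, and $(d_A)^\om=d_{A^\om}$. For $T>0$ let $\cW_T$ be the space of functions
\[
\phi(s)=\int\psi(t)\cos(ts)\,dt,\qquad \psi\in C_0^\infty((-T,T)).
\]

\begin{thm}\label{support}
Let $A\subset\Omega$ be measurable, $T>0$ and $F\in L^2(\Omega)$. Then $1_A\,\phi(\sqrt{\cL})F=0$ for every $\phi\in\cW_T$ if and only if $F=0$ a.e.\ on $\{d_A<T\}$.
\end{thm}

We first transfer the question to individual orbits. By finite speed of propagation \cite{Che},
\begin{equation}\label{finite}
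\|\cos(t\sqrt{L_\om})f\|_{L^2(K,\mu_\om)}\le\|f\|_{L^2(K+B(T),\mu_\om)},\qquad |t|<T,
\end{equation}
for every open $K$. Hence, for $\phi\in\cW_T$, the operator $\phi(\sqrt{L_\om})$ acts on $L^2_\loc(\R^d)$. The function $\phi(\sqrt{L_\om})f$ is smooth by elliptic regularity, and its value at $x$ depends only on the restriction of $f$ to $x+B(T)$.

\begin{lemma}\label{transfer}
If $F\in L^2(\Omega)$ and $\phi\in\cW_T$, then $(\phi(\sqrt\cL)F)^\om=\phi(\sqrt{L_\om})F^\om$ for a.e.\ $\om$.
\end{lemma}

\begin{proof}
For bounded $G$, the function $((1+\cL)^{-1}G)^\om$ is the integral of $G^\om$ against the kernel of $(1+L_\om)^{-1}$. So it solves $(1+L_\om)u=G^\om$ in the sense of distributions. By \eqref{campbell}, a convergent sequence in $L^2(\Omega)$ has a subsequence which converges in $L^2_\loc$ on almost every orbit. The equation therefore holds for all $G\in L^2(\Omega)$ and a.e.\ $\om$. Thus
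\begin{equation}\label{gen}
(\cL U)^\om=L_\om U^\om\quad\text{for a.e. }\om,\text{ whenever }U\text{ is in the domain of }\cL .
\end{equation}

Let $u(t)$ be a jointly measurable version of $\cos(t\sqrt\cL)F$. By \eqref{campbell}, $u^\om\in L^2_\loc(\R^{1+d})$ for a.e.\ $\om$. For $a\in C_0^\infty(\R)$ put $U_a=\int_0^\infty a(t)u(t)\,dt$. By the spectral theorem, $U_a$ is in the domain of $\cL$ and $\cL U_a+U_{a''}=-a'(0)F$. We apply \eqref{gen} for $a$ in a countable dense set. For a.e.\ $\om$ this gives
\begin{equation}\label{weak}
\int_0^\infty\!\!\int u^\om\,(\p_t^2+L_\om)\varphi\ d\mu_\om\,dt=-\int F^\om\,\p_t\varphi(0,\cdot)\,d\mu_\om ,
\end{equation}
first for products $\varphi=a(t)b(x)$, and then by density for all $\varphi\in C_0^\infty(\R^{1+d})$.

We may assume that the function $\psi$ which defines $\phi$ is even. Given $b\in C_0^\infty(\R^d)$, let
\[
\varphi(t)=2\int_t^\infty\frac{\sin((t'-t)\sqrt{L_\om})}{\sqrt{L_\om}}\,\psi(t')\,b\ dt' .
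\]
After a cutoff in $t<-1$, this is an admissible test function. For $t\geq0$ it satisfies $(\p_t^2+L_\om)\varphi=2\psi b$, and $-\p_t\varphi(0)=\phi(\sqrt{L_\om})b$. So \eqref{weak} says that $(\phi(\sqrt\cL)F)^\om$ and $\phi(\sqrt{L_\om})F^\om$ have the same integral against $b\,d\mu_\om$.
\end{proof}

The second step rests on two unique continuation theorems. Let $L=-\Delta+\nabla V\cdot\nabla$ with $V\in C^\infty(\R^d)$, and let $u\in C^\infty(\R^{1+d})$ solve $(\p_t^2+L)u=0$. If $u$ vanishes to infinite order on the segment $(-T,T)\times\{x_0\}$, then it vanishes in a neighborhood of that segment. This is due to Lebeau \cite{Leb}; see also Vessella \cite{Ves}, where general time independent lower order terms are allowed. If $u$ vanishes in a neighborhood of the segment, then Tataru's theorem \cite{Tat} gives
\begin{equation}\label{tataru}
u(t,x)=0\quad\text{for }|t|+|x-x_0|<T;
\end{equation}
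see \cite{KKL,HS} for this form of it.

\begin{prop}\label{supportdet}
Let $L$ be as above, let $A\subset\R^d$ be measurable, and let $f\in L^2_\loc(\R^d)$. Then $\phi(\sqrt L)f=0$ a.e.\ on $A$ for every $\phi\in\cW_T$ if and only if $f=0$ a.e.\ on $\{d_A<T\}$.
\end{prop}

\begin{proof}
For almost every $x\in A$ we have $d_A(x)=0$, and hence $x+B(T)\subset\{d_A<T\}$. So the condition is sufficient, by finite speed of propagation.

Conversely, let $0<\eps<T$, let $\psi_\eps$ be a standard mollifier supported in $(-\eps,\eps)$, and set
\[
u(t)=\int\psi_\eps(t-t')\cos(t'\sqrt L)f\,dt' .
\]
This is a smooth solution of the wave equation. By hypothesis, $u(t)=0$ a.e.\ on $A$ when $|t|<T-\eps$.

A smooth function which vanishes a.e.\ on $A$ vanishes to infinite order at every density point $x_0$ of $A$. Indeed, otherwise its lowest order Taylor term would keep it from vanishing in an open truncated cone with vertex $x_0$. So $u$ vanishes to infinite order on $(-T+\eps,T-\eps)\times\{x_0\}$. By the two theorems just quoted, $u(0,x)=0$ for $|x-x_0|<T-\eps$.

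As $x_0$ runs over the density points of $A$, these balls cover $\{d_A<T-\eps\}$. Since $u(0)\to f$ in $L^2_\loc$ as $\eps\to0$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support}]
In Proposition \ref{supportdet} it suffices, by \eqref{finite}, to let $\psi$ range over a countable subset of $C_0^\infty((-T,T))$ which is dense in the $L^1$ norm. The theorem then follows from Lemma \ref{transfer} and from Proposition \ref{supportdet}, applied on almost every orbit.
\end{proof}

\section{The Observable Algebra}

Let $\cG$ be the $\sigma$-algebra of measurable sets $A\subset\Omega$ with $1_A\in\cN$. A bounded measurable function belongs to $\cN$ if and only if it is $\cG$-measurable. Let $\cA^1$ be the space of bounded real $\cG$-measurable functions $k$ such that $k^\om$ is Lipschitz, with a constant independent of $\om$. Let $\cA^2$ consist of those $h\in\cA^1$ such that $h^\om\in C^1$ and $\nabla h^\om$ is Lipschitz, again with a constant independent of $\om$. For $k\in\cA^1$, $h\in\cA^2$ and $c>0$ we set
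\[
I_ck(\om)=\inf_{y\in\R^d}\big(k^\om(y)+c|y|^2\big),\qquad \nabla h(\om)=\nabla h^\om(0),\qquad \Phi_h(\om)=\tau_{\nabla h(\om)}\om .
\]
Thus $(k\circ\Phi_h)^\om(x)=k^\om(x+\nabla h^\om(x))$. We need the following closure properties.

\begin{thm}\label{closure}
\leavevmode
\begin{enumerate}
\item[(i)] If $A\in\cG$, then $d_A$ is $\cG$-measurable.
\item[(ii)] If $k\in\cA^1$, then $I_ck\in\cA^1$. Moreover $k$ is a uniform limit of elements of $\cA^2$ whose Lipschitz constants are bounded.
\item[(iii)] If $k\in\cA^1$ and $h\in\cA^2$, then $k\circ\Phi_h\in\cA^1$.
\end{enumerate}
\end{thm}

Part (iii) depends on a high frequency limit on $\R^d$. The point is that the limit can be taken with operators whose propagation distance stays bounded. Fix $M>0$ and an even function $\chi\in C_0^\infty((-M-1,M+1))$ equal to $1$ on $[-M,M]$. For $\la\geq1$ let
\[
\phi_\la(s)=\Big(\frac{\la}{2\pi i}\Big)^{1/2}\int\chi(t)\,e^{i\la t^2/2}\cos(ts)\,dt .
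\]
Then $\phi_\la$ and $\overline{\phi_\la}$ belong to $\cW_{M+1}$. Completing the square, we obtain
\begin{equation}\label{phila}
\phi_\la(s)=e^{-is^2/2\la}\,\big(e^{i\p^2/2\la}\chi\big)(s/\la)=e^{-is^2/2\la}\chi(s/\la)+O(\la^{-1})
\end{equation}
uniformly in $s\in\R$. The last step uses $|e^{-i\zeta^2/2\la}-1|\le\zeta^2/2\la$ and the rapid decay of $\hat\chi$.

\begin{lemma}\label{kick}
Let $V\in C^\infty(\R^d)$ and $L=-\Delta+\nabla V\cdot\nabla$. Let $k$ be bounded and continuous. Let $h\in C^1(\R^d)$ be real, with $|\nabla h|\le M$ and $\nabla h$ Lipschitz. Then, as $\la\to\infty$, the operators
\begin{equation}\label{Tla}
T_\la=e^{-i\la h}\ \overline{\phi_\la}(\sqrt L)\ k\ \phi_\la(\sqrt L)\ e^{i\la h}
\end{equation}
converge weakly on $L^2(e^{-V}dx)$ to multiplication by $k(x+\nabla h(x))$.
\end{lemma}

\begin{proof}
Conjugating by $e^{-V/2}$, we may work in $L^2(dx)$ with $L=-\Delta+U$, where $U$ is smooth. Compactly supported functions of Sobolev class $H^2$ lie in the domain of $L$.

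We begin with the free evolution. Let $E_\la(t)=e^{it\Delta/2\la}e^{i\la h}$. For $\eta\in\R^d$ and $f\in L^2$,
\[
\big(E_\la(t)^*e^{i\eta\cdot x}E_\la(t)f\big)(x)=e^{i\eta\cdot x}\,e^{it|\eta|^2/2\la}\,e^{i\la(h(x+t\eta/\la)-h(x))}f(x+t\eta/\la).
\]
The right hand side tends to $e^{i\eta\cdot(x+t\nabla h(x))}f(x)$ in $L^2$. By L\'evy's continuity theorem,
\begin{equation}\label{levy}
\int g\,|E_\la(t)f|^2dx\longrightarrow\int g(x+t\nabla h(x))\,|f(x)|^2dx
\end{equation}
for every bounded continuous $g$.

Next let $f\in C_0^\infty$, and let $\theta\in C_0^\infty$ be equal to $1$ near $\supp f+\overline{B(M)}$. The function $w(t)=E_\la(t)f$ satisfies
\[
\Big(i\p_t-\frac{L}{2\la}\Big)(\theta w)=\nabla\theta\cdot E_\la(t)\big(if\nabla h+\la^{-1}\nabla f\big)+\frac{1}{2\la}(\Delta\theta-U\theta)w .
\]
For $0\le t\le1$ the right hand side is bounded in $L^2$. It tends to zero for each such $t$, by \eqref{levy} applied to the components of $f\nabla h$, with $g=|\nabla\theta|^2$. Likewise $(1-\theta)w(1)\to0$. Duhamel's formula now gives
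\begin{equation}\label{duhamel}
e^{-iL/2\la}e^{i\la h}f-E_\la(1)f\longrightarrow0\quad\text{in }L^2 .
\end{equation}

It remains to insert the frequency cutoff. The self-adjoint operators $A_\la=\la^{-2}e^{-i\la h}Le^{i\la h}$ converge on $C_0^\infty$ to the bounded multiplication operator $|\nabla h|^2$. Hence they converge to it in the strong resolvent sense, and $\chi(\sqrt{A_\la})f\to\chi(|\nabla h|)f=f$. In other words,
\[
\chi(\sqrt L/\la)e^{i\la h}f-e^{i\la h}f\longrightarrow0 .
\]
Together with \eqref{phila} and \eqref{duhamel}, this shows that $\phi_\la(\sqrt L)e^{i\la h}f-E_\la(1)f\to0$. By \eqref{levy},
\[
\langle T_\la f,f\rangle\longrightarrow\int k(x+\nabla h(x))\,|f(x)|^2dx .
\]
The $T_\la$ are uniformly bounded by \eqref{phila}, so the lemma follows by polarization and density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
(i) The operators $1_A\phi(\sqrt\cL)$, $\phi\in\cW_T$, belong to $\cN$. Hence so does the orthogonal projection onto the intersection of their kernels. By Theorem \ref{support}, this projection is multiplication by the indicator of $\{d_A\geq T\}$. Thus $\{d_A\ge T\}\in\cG$ for every $T>0$.

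(ii) The sets $\{k^\om<q\}$ are open, so
\[
I_ck=\inf_{q\in\Q}\big(q+c\,d_{\{k<q\}}^2\big),
\]
which is $\cG$-measurable by (i). The operation $I_c$ does not increase the supremum norm or the Lipschitz constant, so $I_ck\in\cA^1$. By the theorem of Lasry and Lions \cite{LaLi}, the functions $-I_{2n}(-I_nk)$ are $C^1$ along orbits, and their gradients are Lipschitz with a constant depending only on $n$. They converge uniformly to $k$.

(iii) The function $k\circ\Phi_h$ is bounded and uniformly Lipschitz along orbits, so we only need to show that it belongs to $\cN$. Choose $M\geq\sup|\nabla h|$, and let $\mathcal T_\la$ be defined by \eqref{Tla} with $\cL$ in place of $L$. Then $\mathcal T_\la\in\cN$. Let $T_\la^\om$ be the operator \eqref{Tla} formed with $V^\om$, $h^\om$ and $k^\om$, and let $r=2M+3$. For $F,G\in L^2(\Omega)$, formula \eqref{campbell}, Lemma \ref{transfer} and finite speed of propagation give
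\[
\langle\mathcal T_\la F,G\rangle=\frac1{|B(1)|}\ \E\,\big\langle T^\om_\la(1_{B(r)}F^\om),\,1_{B(1)}G^\om\big\rangle_{L^2(\mu_\om)} .
\]
The quantity under the expectation is bounded by a fixed multiple of the product of $\|1_{B(r)}F^\om\|$ and $\|1_{B(1)}G^\om\|$, which is integrable by \eqref{campbell}. By Lemma \ref{kick} and dominated convergence, $\mathcal T_\la\to k\circ\Phi_h$ weakly. Since $\cN$ is weakly closed, $k\circ\Phi_h\in\cN$.
\end{proof}

\section{The Space of Gradients}

Given a sequence $h_1,h_2,\dots$ in $\cA^2$, let
\[
H(\om)=\operatorname{span}\{\nabla h_i(\om):\ i\geq1\}\subset\R^d .
\]
Countably many sequences can be merged into one, so there is a sequence for which $\E\dim H$ is maximal. We fix such a sequence. For a finitely supported real sequence $a$ we write $h_a=\sum a_ih_i$.

Part (iii) of Theorem \ref{closure} gives access to the values of $k^\om$ on the subspace $H(\om)$. The next result says that these values determine $k^\om$.

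\begin{thm}\label{flat}
Let $k\in\cA^1$. For almost every $\om$,
\[
k^\om(x+z)=k^\om(x)\qquad\text{for all }x\in\R^d\text{ and all }z\in H(\om)^\perp .
\]
\end{thm}

The function $\cos|x|$ shows what has to be excluded. Its gradient is radial, so each radial line meets all of its level sets, and yet it is invariant under no translation. We shall see that curved level sets force certain injective maps to expand volume, which is impossible in a stationary medium.

By maximality, $\nabla h\in H$ almost surely for each $h\in\cA^2$. If $k\in\cA^1$, part (ii) of Theorem \ref{closure} shows that $\nabla k^\om$ is a weak-$*$ limit of such gradients. Hence, for a.e.\ $\om$,
\begin{equation}\label{horizontal}
\nabla k^\om(x)\in H^\om(x)\quad\text{for a.e. }x\in\R^d .
\end{equation}
We use \eqref{horizontal} only for countably many functions $k$. We work on an orbit where it holds for all of them, and drop the superscript $\om$. Let
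\[
m=\max_x\dim H(x),\qquad R=\{x:\dim H(x)=m\}.
\]
The set $R$ is open. Near each of its points, $H$ is spanned by $m$ of the Lipschitz vector fields $\nabla h_i$.

\begin{lemma}\label{rank}
The complement of $R$ has measure zero.
\end{lemma}

\begin{proof}
We may assume that $m\geq1$. Choose $\mathbf h=(h_{i_1},\dots,h_{i_m})$ which has rank $m$ at some point. Then $\mathbf h(\R^d)\subset\R^m$ has nonempty interior. For $q\in\Q^m$ and rational $c>0$, the function $k_{q,c}=I_c|\mathbf h-q|$ belongs to $\cA^1$. By \eqref{horizontal}, at almost every $x$ all these functions are differentiable and have gradients in $H(x)$. Fix such a point $x$.

Let $y$ minimize $|\mathbf h(y)-q|+c|x-y|^2$. Then $\nabla k_{q,c}(x)=2c(x-y)$, so $y\in x+H(x)$. Given $z\in\R^d$, choose $q$ with $|\mathbf h(z)-q|\le c$. Then
\[
|\mathbf h(y)-q|+c|x-y|^2\le c+c|x-z|^2 .
\]
As $c\to0$ the points $y$ stay bounded, and any limit point $y^*\in x+H(x)$ satisfies $\mathbf h(y^*)=\mathbf h(z)$. Thus the Lipschitz map $\mathbf h$ sends $x+H(x)$ onto $\mathbf h(\R^d)$. This forces $\dim H(x)\geq m$.
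\end{proof}

We call a point $x\in R$ good if every $\nabla h_i$ is differentiable at $x$ and
\begin{equation}\label{transport}
(I+\nabla^2h_a(x))\,H(x+\nabla h_a(x))\subset H(x)\quad\text{for all }a .
\end{equation}
At such a point the Hessians $\nabla^2h_a(x)$ are symmetric.

\begin{lemma}\label{good}
Almost every point is good. Let $x$ be good, and let $v=\nabla h_a(x)$ and $S=\nabla^2h_a(x)$. If $I+tS$ is invertible and $x+tv\in R$, then
\begin{equation}\label{line}
H(x+tv)=(I+tS)^{-1}H(x)\quad\text{and}\quad v\in H(x+tv).
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{closure}, $h_j\circ\Phi_{h_a}\in\cA^1$. So \eqref{horizontal} and the chain rule give, for a.e.\ $x$, all $j$ and all rational $a$,
\[
(I+\nabla^2h_a(x))\,\nabla h_j(x+\nabla h_a(x))\in H(x).
\]
By continuity this holds for all real $a$, which proves \eqref{transport}.

At a good point, replace $a$ by $ta$ in \eqref{transport}. The first assertion in \eqref{line} follows by comparing dimensions. We also get $(I+tS)\nabla h_a(x+tv)\in H(x)$ for all $t$. Differentiating at $t=0$, we find that $Sv\in H(x)$. Hence $(I+tS)v\in H(x)$, and this gives the second assertion.
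\end{proof}

The next lemma is where the volume argument enters.

\begin{lemma}\label{hessian}
On almost every orbit, $H$ is locally constant on $R$. Moreover, for almost every $x$, all the Hessians $\nabla^2h_a(x)$ map $\R^d$ into $H(x)$.
\end{lemma}

\begin{proof}
Fix a subspace $N\subset\R^d$ and a vector $w\in\R^d$. Let $R_N$ be the open set of points $x\in R$ with $H(x)\oplus N=\R^d$. For $x\in R_N$ let $v(x)$ be the unique point of $H(x)\cap(w+N)$. The map $v$ is locally Lipschitz on $R_N$, and it is differentiable at good points.

Let $x\in R_N$ be good. Choose any $a$ with $\nabla h_a(x)=v(x)$, and put $S=\nabla^2h_a(x)$. The vector field $v-\nabla h_a$ takes values in $H$ and vanishes at $x$, so its derivative at $x$ has range in $H(x)$. On the other hand, $Dv(x)$ has range in $N$. Therefore
\begin{equation}\label{Dv}
Dv(x)=P_NS,
\end{equation}
where $P_N$ is the projection onto $N$ along $H(x)$.

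For $t>0$ define
\[
G_t=\{x\in R_N:\ x+tv(x)\in R_N\ \text{ and }\ v(x+tv(x))=v(x)\}.
\]
We claim that almost every $x\in R_N$ belongs to $G_t$ for almost every $t$. For fixed $t$, Lemma \ref{rank} and the area formula show that the set where $\det(I+tDv(x))\neq0$ and $x+tv(x)\notin R$ is null. For fixed $x$, the determinant vanishes for only finitely many $t$. By Fubini's theorem, for almost every $x\in R_N$ we have $x+tv(x)\in R$ for almost every $t$. Take such an $x$ which is good. For all but finitely many $t$, the matrix $I+tS$ is invertible and $H(x)\oplus(I+tS)N=\R^d$. Indeed, each condition says that a polynomial in $t$, which is nonzero at $t=0$, does not vanish. By \eqref{line}, for almost every $t$ the space $H(x+tv(x))$ is complementary to $N$ and contains $v(x)$. This proves the claim.

The map $x\mapsto x+tv(x)$ is injective on $G_t$, because $y\mapsto y-tv(y)$ is a left inverse. So for $r,b>0$ the area formula gives
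\begin{equation}\label{area}
\int_{B(r)\cap G_t\cap\{|v|\le b\}}|\det(I+tDv)|\,dx\le|B(r+tb)| .
\end{equation}
The constructions of $R_N$, $G_t$, $v$ and $Dv$ are measurable and commute with translations. They therefore come from sets and functions on $\Omega$, which we denote by the same symbols. We take the expectation of \eqref{area}, divide by $|B(r)|$, and let first $r$ and then $b$ tend to infinity. This gives $\E\big[1_{G_t}|\det(I+tDv)|\big]\le1$. Averaging in $t$ and using the claim, we obtain
\[
\E\Big[1_{R_N}\,\frac1n\int_0^n|\det(I+tDv)|\,dt\Big]\le1\qquad\text{for all }n\geq1 .
\]
For a nonconstant polynomial the average inside the brackets tends to infinity with $n$. By Fatou's lemma, the polynomial $\det(I+tDv)$ is almost surely constant on $R_N$. That is, $Dv$ is nilpotent.

Now let $(N,w)$ range over a countable dense set. By \eqref{Dv} and continuity, the following holds at almost every point $x$ of almost every orbit: for every $a$ and every complement $N$ of $H(x)$, the matrix $P_NS$ is nilpotent, where $S=\nabla^2h_a(x)$.

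Let $\Pi$ be the orthogonal projection onto $H(x)^\perp$. The projections $P_N$ are exactly the maps $\Pi+C\Pi$, with $C:H(x)^\perp\to H(x)$ linear. Taking $C=0$, we see that the symmetric matrix $\Pi S\Pi$ is nilpotent, and hence zero. Taking traces, we then get $\tr(C\Pi S)=0$ for every $C$, so $\Pi S$ vanishes on $H(x)$. Thus $\Pi S=0$, which is the second assertion of the lemma.

By \eqref{Dv}, $Dv=0$ almost everywhere on $R_N$, for every $N$ and $w$. So the locally Lipschitz maps $v$ are locally constant. Since $H(x)$ is the set of all vectors $v(x)$ as $w$ varies, the same is true of $H$ on $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
For a.e.\ $\om$ the origin belongs to $R$. Let $R_0$ be the component of $R$ which contains it. By Lemma \ref{hessian}, $H$ is equal to $H_0=H(\om)$ on $R_0$. So on $R_0$ the functions $h_i$, and hence their gradients, are locally invariant under translations by $H_0^\perp$.

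For $x\in R_0$, consider the set of $z\in H_0^\perp$ such that $x+z\in R_0$ and $\nabla h_i(x+z)=\nabla h_i(x)$ for all $i$. We have just seen that it is open in $H_0^\perp$. It is also closed. Indeed, at a limit point the gradients still span $H_0$, so the limit point lies in $R$, and hence in $R_0$. Therefore $R_0+H_0^\perp=R_0$, and it follows that $R_0+H_0=\R^d$.

The set $Z=\{y:H(y)\subset H_0\}$ is closed. Let $x\in R_0$ be a good point at which the conclusion of Lemma \ref{hessian} holds, and let $v=\nabla h_a(x)$ and $S=\nabla^2h_a(x)$. The matrix $I+tS$ preserves $H_0$. So \eqref{transport} shows that $x+tv\in Z$ whenever $I+tS$ is invertible, and hence for all $t$. Thus $x+H_0\subset Z$. Such points $x$ are dense in $R_0$, so $Z\supset R_0+H_0=\R^d$.

By \eqref{horizontal}, $\nabla k^\om\in H_0$ almost everywhere. Since $k^\om$ is Lipschitz, it is invariant under translations by $H_0^\perp$.
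\end{proof}

\section{Proof of Theorem \ref{main}}

We first replace the scenery by a Lipschitz field that carries the same information. For $q\in\Q$ let
\[
\rho_q=\min\big(1,d_{\{\xi\le q\}}\big),\qquad\rho=(\rho_q)_{q\in\Q}.
\]
By Theorem \ref{closure}, $\rho_q\in\cA^1$. If $\xi^\om$ is lower semicontinuous at $x$ and $q<\xi^\om(x)$, then $\rho_q^\om(x)>0$. On the other hand, $\rho^\om_q=0$ at almost every point of $\{\xi^\om\le q\}$. So by \eqref{hypxi},
\begin{equation}\label{recover}
\xi=\sup\{q\in\Q:\ \rho_q>0\}\quad\text{almost surely.}
\end{equation}
This is the only use of \eqref{hypxi}.

The field $\rho^\om$ belongs to the space $\cK$ of maps $\R^d\to[0,1]^\Q$ with $1$-Lipschitz components. With the topology of locally uniform convergence of each component, $\cK$ is compact and metrizable. Its Borel $\sigma$-algebra is generated by the evaluation maps.

\begin{prop}\label{frame}
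In any medium there is a $\cG$-measurable map $\kappa:\Omega\to\cK$ with the following property. For almost every $\om$ there exists $O\in\mathrm O(d)$ such that $\kappa(\om)=\rho^\om\circ O$.
\end{prop}

\begin{proof}
By part (iii) of Theorem \ref{closure}, the inner products
\[
\nabla h_i\cdot\nabla h_j=\lim_{n\to\infty}n\,\big(h_j\circ\Phi_{h_i/n}-h_j\big)
\]
are $\cG$-measurable. Apply the Gram--Schmidt procedure to $\nabla h_1(\om),\nabla h_2(\om),\dots$, skipping each vector that depends on the preceding ones. It produces an orthonormal basis of $H(\om)$,
\[
e_l(\om)=\sum_i a_{li}(\om)\nabla h_i(\om),\qquad1\le l\le\dim H(\om).
\]
The dimension, the indices retained and the coefficients $a_{li}$ are Borel functions of the inner products, so they are $\cG$-measurable. Define
\[
\kappa(\om)(x)=\rho^\om\Big(\sum_{l\le\dim H(\om)}x_l\,e_l(\om)\Big).
\]

For fixed $a$, the function $\rho_q^\om(\nabla h_a(\om))=\rho_q\circ\Phi_{h_a}(\om)$ is $\cG$-measurable, by Theorem \ref{closure}. It is also continuous in any finite set of the coefficients $a_i$. Split $\Omega$ into the countably many sets of $\cG$ on which the retained indices are fixed. On each of them we may substitute the $\cG$-measurable coefficients $a_i=\sum_lx_la_{li}$. This shows that $\kappa$ is $\cG$-measurable.

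Finally, complete the $e_l(\om)$ to an orthonormal basis of $\R^d$, and let $O$ be the matrix with these columns. Theorem \ref{flat}, applied to each $\rho_q$, gives $\kappa(\om)=\rho^\om\circ O$ for a.e.\ $\om$.
\end{proof}

We now take two ergodic media as in Theorem \ref{main}, on spaces $(\Omega_j,\PP_j)$, $j=1,2$. Let $Q_j=e^{-V_j}\PP_j$ be the corresponding probability measures $\PP_V$. Let $\Lambda_j$ be the law of the record when $\om$ is distributed according to $Q_j$. Since $Q_j$ is equivalent to $\PP_j$, the measure $\Lambda_j$ is equivalent to the law of the record in Theorem \ref{main}.

\begin{lemma}\label{ergodic}
Each $\Lambda_j$ is invariant and ergodic under the shift.
\end{lemma}

\begin{proof}
Under $Q_j$, the sequence $(\om_n)$ is a stationary Markov chain with transition operator $\cP_1$. It suffices to show that a bounded real function $F$ with $\cP_1F=F$ is constant. For such an $F$, the mean of $(F(\om_1)-F(\om_0))^2$ is $2\langle F-\cP_1F,F\rangle=0$. Since $p_1^\om>0$, we get $F(\tau_x\om)=F(\om)$ for almost every $(x,\om)$. As the medium is ergodic, $F$ is constant.
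\end{proof}

By Birkhoff's theorem, one record almost surely determines $\Lambda_j$. If $\Lambda_1\neq\Lambda_2$, these measures are carried by disjoint shift invariant sets. So the hypothesis of Theorem \ref{main} implies that
\begin{equation}\label{equal}
\Lambda_1=\Lambda_2 .
\end{equation}

Consider the disjoint union $\Omega=\Omega_1\sqcup\Omega_2$ with the measure $\PP=\frac12(\PP_1+\PP_2)$. This is again a medium, and from now on $\cN$, $\cG$, $\rho$ and $\kappa$ refer to it. Let
\[
\mathcal T=1_{\{\xi\in J_0\}}\,\cP_1\,1_{\{\xi\in J_1\}}\,\cP_1\cdots\cP_1\,1_{\{\xi\in J_n\}},
\]
where $n\geq0$ and $J_0,\dots,J_n$ are Borel subsets of $\R$. By the Markov property,
\[
\langle\mathcal T1,1_{\Omega_j}\rangle=\tfrac12\,\Lambda_j(Y_0\in J_0,\dots,Y_n\in J_n).
\]
So \eqref{equal} says that the functional $\mathcal T\mapsto\langle\mathcal T1,1_{\Omega_1}-1_{\Omega_2}\rangle$ vanishes on all such products. Their span is a unital $*$-algebra, and it is weakly dense in $\cN$ by von Neumann's bicommutant theorem. The functional is weakly continuous, so it vanishes on $\cN$. Taking $\mathcal T=1_A$, we obtain
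\begin{equation}\label{agree}
Q_1(A\cap\Omega_1)=Q_2(A\cap\Omega_2)\quad\text{for every }A\in\cG .
\end{equation}

Let $\nu_j$ be the law of $\rho^\om\in\cK$ under $\PP_j$. Let $\nu_j^O$ be its image under the map $\zeta\mapsto\zeta\circ O$. Define $\mathcal E_j\subset\cK$ to be the set of $\zeta$ whose empirical measures
\[
\frac1{|B(n)|}\int_{B(n)}\delta_{\zeta(x+\cdot)}\,dx
\]
converge weakly, as $n\to\infty$, to $\nu_j^O$ for some $O\in\mathrm O(d)$. This set is Borel, because $\{\nu_j^O:O\in\mathrm O(d)\}$ is compact. It is invariant under composition with orthogonal maps.

By Wiener's ergodic theorem, $\rho^\om\in\mathcal E_j$ for almost every $\om\in\Omega_j$. By Proposition \ref{frame}, the same is true of $\kappa(\om)$. Applying \eqref{agree} to $A=\{\kappa\in\mathcal E_1\}$, we find that $\kappa(\om)\in\mathcal E_1\cap\mathcal E_2$ for almost every $\om\in\Omega_2$. In particular $\mathcal E_1\cap\mathcal E_2$ is not empty, and therefore
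\begin{equation}\label{laws}
\nu_2=\nu_1^O\quad\text{for some }O\in\mathrm O(d).
\end{equation}

By \eqref{recover} and stationarity, for each fixed $x$ we have $\xi^\om(x)=\sup\{q:\rho_q^\om(x)>0\}$ almost surely. Hence \eqref{laws} implies that the two fields in \eqref{conclusion} have the same finite dimensional distributions. Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{corwalk}]
Let $D=(D_1,\dots,D_d)$ be the commuting self-adjoint generators of the unitary group $F\mapsto F\circ\tau_x$ on $L^2(\Omega)$. Since $V=0$, we have $\cL=|D|^2$, and the transition operator of the medium seen from the new walk is $\Theta(\cL)$. The function $\Theta$ is real, continuous and injective. So $\Theta(\cL)$ generates the same von Neumann algebra as $\cP_1$. Since $\Theta(0)=1$, the two operators also have the same fixed vectors. The proof above therefore applies with $\Theta(\cL)$ in place of $\cP_1$.
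\end{proof}

\begin{proof}[Proof of Corollary \ref{corper}]
Let $\Omega_j$ be the torus on which $f_j$ is defined, with its Haar measure, and let $\xi_j=f_j$ and $V_j=0$. The law of $(f_j(W_n))_{n\geq1}$ is absolutely continuous with respect to $\Lambda_j$. If $\Lambda_1\ne\Lambda_2$, these two measures are carried by disjoint shift invariant sets, which contradicts the hypothesis. So \eqref{equal} holds, and hence \eqref{laws} does.

The measure $\nu_j$ is carried by the translates of the field $\rho^{(j)}$ associated with $f_j$. It follows that $\rho^{(2)}=\rho^{(1)}\circ\sigma$ for some isometry $\sigma$. By \eqref{recover}, $f_2=f_1\circ\sigma$ almost everywhere.
\end{proof}

\end{document}
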